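\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\DeclareMathOperator{\cw}{cw}
\DeclareMathOperator{\mw}{mw}
\DeclareMathOperator{\mix}{mix}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\priv}{priv}
\DeclareMathOperator{\pool}{pool}
\DeclareMathOperator{\opn}{open}
\DeclareMathOperator{\fringe}{fringe}
\DeclareMathOperator{\at}{at}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FPT}{\mathsf{FPT}}
\newcommand{\Wone}{\mathsf{W[1]}}

\title{Tight bounds for approximating clique-width}
\author{Claude}
\date{Autonomous unpublished manuscript}

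\begin{document}
\maketitle

\begin{abstract}
Many hard graph problems, including connectivity problems, can be solved in time $2^{\Oh(k)}n^{\Oh(1)}$ once a clique-expression with $k$ labels is known. For treewidth and rank-width, a decomposition of width $\Oh(k)$ can itself be found in single-exponential time. Vatshelle (2012) asked whether the same is true for clique-width. The first fixed-parameter constant-factor approximation was found only recently, by Kwon (2026), and it takes time $2^{\Oh(k^{10})}n^2$.

We answer Vatshelle's question negatively, assuming $\FPT\neq\Wone$, and determine the optimal dependence on $k$:
\begin{itemize}
\item in deterministic time $2^{\Oh(k^3)}n^{\Oh(1)}$ one can find a $4k$-expression or conclude that the clique-width exceeds $k$, and
\item unless $\FPT=\Wone$, no algorithm with running time $2^{o(k^3)}n^{\Oh(1)}$ approximates clique-width within any constant factor.
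\end{itemize}
\end{abstract}

\section{Introduction}

An algorithm based on a width-parameter has two tasks: it must find a decomposition, and it must solve the problem along that decomposition. For clique-width, the second task is well understood. For example, Hegerfeld and Kratsch~\cite{HK} solve \textsc{Connected Vertex Cover} in time $6^kn^{\Oh(1)}$ and \textsc{Connected Dominating Set} in time $5^kn^{\Oh(1)}$, and Bojikian and Kratsch~\cite{BK24} solve \textsc{Steiner Tree} in time $3^kn^{\Oh(1)}$. These randomized algorithms all expect a $k$-expression as part of the input. Hegerfeld and Kratsch single out this assumption as a major obstacle to using them.

We study the cost of the first task. For treewidth~\cite{Korhonen} and rank-width~\cite{OS}, a decomposition of width $\Oh(k)$ can be found in time $2^{\Oh(k)}n^{\Oh(1)}$. For clique-width, the known fixed-parameter algorithms long went through rank-width and could return exponentially many labels. Recently, Kwon~\cite{Kwon} showed how to find a $2k$-expression in time $2^{\Oh(k^{10})}n^2$. His paper leaves open the question of Vatshelle~\cite[Open Problem~7]{Vatshelle} whether width $\Oh(k)$ is attainable in time $2^{\Oh(k)}n^{\Oh(1)}$. The question is phrased for module-width, which is within a factor of two of clique-width. A positive answer would let every single-exponential algorithm on clique-expressions run in single-exponential time on the bare graph.

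We show that the correct exponent is cubic in $k$. Our first result is a faster algorithm.

\begin{thm}\label{thm:algo}
There is a deterministic algorithm that, given an $n$-vertex graph $G$ and an integer $k\geq1$, runs in time $2^{\Oh(k^3)}n^{\Oh(1)}$ and either returns a $4k$-expression for $G$ or correctly reports that $\cw(G)>k$.
\end{thm}

Our second result is that this running time cannot be improved, however large a constant ratio we accept, and even if we only ask for an estimate of the width.

\begin{thm}\label{thm:lb}
Let $\alpha\geq1$ be any constant. Unless $\FPT=\Wone$, no algorithm distinguishes $\cw(G)\leq k$ from $\cw(G)>\alpha k$ in time $2^{o(k^3)}n^{\Oh(1)}$.
\end{thm}

Thus finding a good expression is much more expensive than running the above algorithms on it. Up to the value of the ratio, both theorems carry over to every parameter that is within a constant factor of clique-width, such as module-width and NLC-width. Combined with a structural lemma of Kwon, our algorithm also improves the dependence on $k$ for his ratio of two.

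\begin{cor}\label{cor:two}
In time $2^{\Oh(k^4)}n^{\Oh(1)}$ one can decide whether $G$ has module-width at most $k$. Within the same time one can find a $2k$-expression or correctly report that $\cw(G)>k$.
\end{cor}

\begin{table}[h]
\centering
\begin{tabular}{l|l|l}
Number of labels & Running time & Reference\\ \hline
$2^{3k+2}-1$ & $2^{\Oh(k)}n^{\Oh(1)}$ & \cite{OS}\\
$2k$ & $2^{\Oh(k^{10})}n^{2}$ & \cite{Kwon}\\
$2k$ & $2^{\Oh(k^4)}n^{\Oh(1)}$ & Corollary~\ref{cor:two}\\
$4k$ & $2^{\Oh(k^3)}n^{\Oh(1)}$ & Theorem~\ref{thm:algo}\\
$\alpha k$, any constant $\alpha$ & no $2^{o(k^3)}n^{\Oh(1)}$ & Theorem~\ref{thm:lb}
\end{tabular}
\caption{Finding an expression for a graph of clique-width at most $k$. The last row assumes $\FPT\neq\Wone$. We do not optimize the polynomial factors.}
\end{table}

\paragraph{Further Related Work.}
Computing clique-width is NP-hard~\cite{FRRS}, and Balab\'an~\cite{Balaban} proves that this remains so for the fixed value $k=92$. Bonnet~\cite{Bonnet} rules out constant-factor approximations in polynomial time unless $\mathsf P=\mathsf{NP}$. Neither result excludes a single-exponential constant-factor approximation. Indeed, Bonnet's theorem also applies to treewidth.

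Some problems can be solved without constructing an expression. Oum, S\ae ther, and Vatshelle~\cite{OSV} obtain running time $2^{\Oh(k\log k)}n^{\Oh(1)}$ for vertex partitioning problems in this way. By Theorem~\ref{thm:lb}, an approach that first computes an $\Oh(k)$-expression cannot match this bound.

Running-time lower bounds are traditionally based on the Exponential-Time Hypothesis, of which a refutation has been announced~\cite{OpenAI}. Like the recent bounds of Molter~\cite{Molter}, ours needs only $\FPT\neq\Wone$.

\section{Technical Overview}

Both proofs work with \emph{layouts}, that is, binary trees whose leaves are the vertices. The cost of a subtree is the number of distinct neighborhoods that its vertices have outside of it.

\subsection{Algorithmic Techniques}

\paragraph{Iterative Compression.}
We follow the framework of Kwon~\cite{Kwon} and search for a good layout $\LL$ by dynamic programming along a slightly worse layout $\TT$. Several tools that we use appear in his paper: counting minimal mixed subtrees, marking row and column bases of a cut, and splitting the cost across a cut with the help of certain subspaces. We prove the versions needed here.

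\paragraph{Unmixing.}
The state space depends on how many disjoint subtrees of $\LL$ meet both sides of a cut of $\TT$. Kwon treats the cuts one at a time and reduces this number to $\Oh(k^2)$ without changing the width. We treat all cuts at once and reduce it to $\Oh(k)$. This doubles the width, but only once.

\paragraph{Signatures.}
After unmixing, the subtrees that meet both sides of a cut form $\Oh(k)$ paths. Each path can be summarized in $\Oh(k^2)$ bits, using the typical sequences of Bodlaender and Kloks~\cite{BK96}. Partial solutions with equal summaries are interchangeable, so we keep one for each summary.

\subsection{Lower Bound Approach}

\paragraph{Events.}
We first design a gadget that turns a layout into a tree-shaped schedule of \emph{events}. An event may require that one of several other events has happened below it. It may also \emph{deposit} neighborhoods, which occupy labels until some other event happens. Equal neighborhoods share a label, even when they come from distant gadgets.

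\paragraph{Where the Cube Comes From.}
A label represents a neighborhood of $\Theta(k)$ bits, so one branch of a layout holds $\Theta(k^2)$ bits. We distribute an error-correcting encoding of a clique over $\Theta(k)$ branches, whose labels are freed one branch at a time. Hence width $f(\kappa)(\log N)^{1/3}$ suffices to select a $\kappa$-clique in an $N$-vertex graph.

\paragraph{Amplifying the Gap.}
A layout may skip the test for a clique, at the price of holding $\Omega(k)$ additional labels. We nest the construction a constant number of times. If there is no clique, then every layout of small width has to pay this price on all levels simultaneously.

\section{Preliminaries}

Graphs are finite, simple, and nonempty. We write $[m]=\{1,\dots,m\}$, and logarithms are binary. As usual in parameterized complexity, the convergence in $o(\cdot)$ is assumed to be computable. Without this convention, Theorem~\ref{thm:lb} holds for the version of $\FPT$ that allows arbitrary functions of the parameter.

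\paragraph{Clique-Width and Layouts.}
A \emph{$k$-expression} builds a graph with vertex labels from $[k]$ by creating vertices, taking disjoint unions, renaming labels, and adding all edges between two label classes. The clique-width $\cw(G)$ is the least $k$ for which $G$ has a $k$-expression.

Let $G=(V,E)$ and $S\subseteq V$. The \emph{external neighborhood} of $v\in S$ is $N(v)\setminus S$, and we put
\[
\mu(S)=|\{N(v)\setminus S : v\in S\}|.
\]
Enlarging a set never separates two of its vertices that have equal external neighborhoods. Hence $\mu(S\cup S')\leq\mu(S)+\mu(S')$.

A \emph{layout} of a nonempty set $B\subseteq V$ is a rooted tree with leaf set $B$ in which every inner node has two children. We identify a node with its \emph{cluster}, the set of leaves below it. The \emph{width} of the layout is the maximum of $\mu(S)$ over its clusters $S$, where $\mu$ is always evaluated in $G$. A layout of $G$ is a layout of $V$. The \emph{module-width} $\mw(G)$ is the minimum width of a layout of $G$. It does not increase when vertices are deleted.

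\begin{lem}[Rao~\cite{Rao}; see also {\cite[Proposition~2.1]{Kwon}}]\label{lem:rao}
We have $\mw(G)\leq\cw(G)\leq2\mw(G)$. A layout of $G$ of width $K$ can be turned into a $2K$-expression in polynomial time.
\end{lem}

The \emph{cut matrix} of $X\subseteq V$ is the adjacency matrix between $X$ and $V\setminus X$, taken over $\mathbb F_2$. Its rank is at most $\mu(X)$. A set is \emph{$X$-mixed} if it meets both $X$ and $V\setminus X$. We write $\mix_\LL(X)$ for the number of inclusion-minimal $X$-mixed clusters of a layout $\LL$. This is also the maximum number of pairwise disjoint $X$-mixed clusters. Note that $\mix_\LL(X)=\mix_\LL(V\setminus X)$.

\paragraph{Typical Sequences.}
An \emph{extension} of a sequence is obtained by repeating entries in place.

\begin{lem}[Bodlaender and Kloks~{\cite[Section~3]{BK96}}]\label{lem:typical}
There is a polynomial-time computable map $\tau$, sending each nonempty sequence over $\{0,\dots,K\}$ to a subsequence, with the following properties.
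\begin{enumerate}
\item The map $\tau$ takes $2^{\Oh(K)}$ values.
\item For every sequence $a$ and entry $x$, we have $\tau(a,x)=\tau(\tau(a),x)$.
\item If $\tau(a)=\tau(a')$, then $a'$ has an extension that is entrywise at most an equally long extension of $a$.
\end{enumerate}
\end{lem}

\begin{cor}\label{cor:path}
If $\tau(a_1,\dots,a_p)=\tau(a'_1,\dots,a'_q)$, then there is a lattice path from $(1,1)$ to $(p,q)$ with steps $(1,0)$ and $(0,1)$ such that $a'_j\leq a_i$ at each of its points $(i,j)$.
\end{cor}

\begin{proof}
The two extensions give such a path, except that it may have diagonal steps from $(i,j)$ to $(i+1,j+1)$. Reroute such a step through $(i,j+1)$ if $a'_{j+1}\leq a'_j$, and through $(i+1,j)$ otherwise.
\end{proof}

\section{Dynamic Programming Algorithm}

Throughout this section, $\TT$ is a given layout of $G=(V,E)$ of width at most $\ell$.

\subsection{Unmixing a Layout}

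\begin{lem}\label{lem:unmix}
If $\mw(G)\leq k$, then $G$ has a layout $\LL'$ of width at most $2k$ such that $\mix_{\LL'}(X)\leq4\ell$ for all $X\in\TT$.
\end{lem}

\begin{proof}
For each $Z\in\TT$ other than $V$, fix a nonempty set $W(Z)$ of at most $2\ell$ vertices that contains a row basis and a column basis of the cut matrix of $Z$. Put $W(V)=\emptyset$. If two vertices on the same side of the cut $(Z,V\setminus Z)$ have the same neighbors in $W(Z)$, then they have the same neighbors on the whole other side.

Say that $S\subseteq V$ \emph{avoids} $Z\in\TT$ if $S\cap W(Z)=\emptyset$. If $S$ avoids $Z_0,Z_1,\dots,Z_p$, then
\begin{equation}\label{eq:restrict}
\mu\bigl((S\cap Z_0)\setminus(Z_1\cup\dots\cup Z_p)\bigr)\leq\mu(S).
\end{equation}
Indeed, take two vertices of the set on the left that have the same neighbors outside $S$. They agree on every $W(Z_i)$. Hence they agree on $V\setminus Z_0$ and on $Z_1,\dots,Z_p$, and so on the whole complement of that set.

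\emph{Atoms.}
Let $\LL$ be a layout of width at most $k$. For $S\in\LL$ and $v\in S$, the \emph{home} of $v$ with respect to $S$ is the smallest $Z\in\TT$ that contains $v$ and is avoided by $S$. The \emph{atoms} of $S$ are the classes of vertices with equal home. The atom with home $Z_0$ is obtained from $S\cap Z_0$ by removing all $Z\subsetneq Z_0$ that $S$ avoids.

A child $M$ of $S$ avoids everything that $S$ avoids. So the home of $v\in M$ with respect to $S$ is the smallest cluster of $\TT$ that is avoided by $S$ and contains the home of $v$ with respect to $M$. In particular, every atom of $M$ lies within an atom of $S$. The root $V$ avoids only $V$, so it has a single atom.

\emph{Construction.}
We build a layout of every atom, going bottom-up in $\LL$. Atoms of leaves are single vertices. Let $P$ be an atom of an inner cluster $S$. List the atoms $A_1,\dots,A_q$ of the two children of $S$ that lie in $P$, ordered by non-increasing size of their homes. Combine their layouts one after another, creating the \emph{prefixes} $A_1\cup\dots\cup A_j$, $2\leq j\leq q$, as new clusters. Let $\LL'$ be the layout obtained for $V$.

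\emph{Width.}
Let $D$ be a prefix and $M$ a child of $S$. Suppose that the list contains an atom $A$ of $M$, with home $Z$, that is not included in $D$. Every vertex of $P\cap M\cap Z$ lies in $A$ or in an atom with a smaller home, and therefore not in $D$. Thus $D\cap M$ is obtained from $P\cap M$ by removing the homes of all such atoms $A$. Now~\eqref{eq:restrict}, applied to $M$, gives $\mu(D\cap M)\leq k$. Summing over the two children yields $\mu(D)\leq2k$.

\emph{Mixed clusters.}
Fix $X\in\TT$ with $X\neq V$. If an atom of $S$ meets $X$, then its home is either contained in $X$ or is the smallest cluster of $\TT$ that contains $X$ and is avoided by $S$. Hence $S$ has at most one $X$-mixed atom, and if it has one, then $S$ meets $W(X)$. The prefixes of one atom form a chain. So each $S$ creates at most one minimal $X$-mixed cluster of $\LL'$, and does so only if it has an $X$-mixed atom.

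Suppose that one child of $S$ has an $X$-mixed atom $A$ and the other child avoids $X$. All other atoms of the two children that meet $X$ have their homes inside $X$, whereas the home of $A$ properly contains $X$. Therefore every $X$-mixed prefix properly contains $A$, and none of them is minimal.

Consequently, a minimal $X$-mixed cluster is created at $S$ only in two cases. In the first, $S$ has an $X$-mixed atom and its children have none. Such clusters $S$ are pairwise disjoint and meet $W(X)$, so there are at most $2\ell$ of them. In the second, both children of $S$ meet $W(X)$, which happens at most $2\ell-1$ times.
\end{proof}

\subsection{Traces and Signatures}

Fix integers $K,H\geq1$ and a cluster $X\in\TT$ with $X\neq V$. Let $Y=V\setminus X$. We identify vertex sets with vectors over $\mathbb F_2$ and define
\[
U_X=\operatorname{span}\{N(y)\cap X:y\in Y\},\qquad
U_Y=\operatorname{span}\{N(x)\cap Y:x\in X\}.
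\]
Both spaces have dimension at most $\ell$. For $B\subseteq X$ and $C\subseteq Y$, define the subspaces
\[
U_X[B]=\{z\in U_X:z\subseteq B\},\qquad U_Y[C]=\{z\in U_Y:z\subseteq C\}.
\]

Let $B\subseteq X$ and let $Q$ be a subspace of $U_Y$. The \emph{profile} of $x\in B$ is the pair
\[
\bigl(N(x)\cap(X\setminus B),\ (N(x)\cap Y)+Q\bigr),
\]
whose second component is a coset of $Q$. The profile is \emph{shareable} if its first component equals $z\setminus B$ for some $z\in U_X$. In this case $z$ is unique modulo $U_X[B]$, and we record the profile as the pair of cosets $(z+U_X[B],(N(x)\cap Y)+Q)$. Let $\sh(B,Q)$ be the set of recorded pairs, and let $\priv(B,Q)$ be the number of distinct profiles that are not shareable. The definition gives
\begin{equation}\label{eq:monotone}
B\subseteq B'\ \text{ and }\ U_X[B]=U_X[B']\quad\Longrightarrow\quad\sh(B,Q)\subseteq\sh(B',Q).
\end{equation}
For $C\subseteq Y$ and a subspace $P$ of $U_X$, define $\sh(C,P)$ and $\priv(C,P)$ symmetrically, again listing the coset in $U_X$ first.

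\begin{lem}\label{lem:split}
Let $B\subseteq X$, $C\subseteq Y$, $P=U_X[B]$, and $Q=U_Y[C]$. Then
\[
\mu(B\cup C)=\priv(B,Q)+\priv(C,P)+|\sh(B,Q)\cup\sh(C,P)|.
\]
\end{lem}

\begin{proof}
Let $S=B\cup C$. Two vertices of $B$ have the same external neighborhood exactly if they have the same profile, and likewise for $C$. The map $(z+P,z'+Q)\mapsto(z\cup z')\setminus S$ on $U_X/P\times U_Y/Q$ is well-defined and injective. The external neighborhood of a vertex lies in its image exactly if the profile is shareable, and then it is the image of the recorded pair. Finally, a common external neighborhood of $x\in B$ and $y\in C$ equals $((N(y)\cap X)\cup(N(x)\cap Y))\setminus S$, so it lies in the image.
\end{proof}

Our partial solutions describe the mixed clusters of a layout as seen from $X$. Call a set \emph{buildable} if it has a layout of width at most $K$.

\begin{dfn}
A \emph{trace} is a rooted ordered tree in which every node has at most two children. Each node carries a pair $(B,Q)$, where $\emptyset\neq B\subseteq X$, $Q$ is a subspace of $U_Y$, and $\priv(B,Q),|\sh(B,Q)|\leq K$. We require the following.
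\begin{enumerate}
\item At a leaf, $B$ is buildable.
\item At a node with one child $(B_0,Q_0)$, either $B=B_0$, or $Q=Q_0$ and $B$ is the disjoint union of $B_0$ and a buildable set.
\item At a node with two children, $B$ is the disjoint union of their sets.
\end{enumerate}
A trace comes with layouts of width at most $K$ for the buildable sets in conditions 1 and 2. It \emph{uses} the clusters of these layouts and the sets $B$ at its nodes. It is \emph{complete} if $B=X$ at the root.
\end{dfn}

The sets used by a trace form a laminar family, so there are at most $2n$ of them.

The \emph{context} of a node $(B,Q)$ is $(U_X[B],Q)$. Its \emph{color} is its context together with $\sh(B,Q)$, and its \emph{value} is $\priv(B,Q)$. Keep only those edges of the trace that join a node with exactly one child to a child of the same context. The resulting components are vertical paths, which we call \emph{segments}. Doing the same with colors in place of contexts divides the segments into \emph{runs}.

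\begin{dfn}
The \emph{signature} of a trace is the tree obtained by contracting every run to one node. This node is labeled with the color of the run and with $\tau(a)$, where $a$ lists the values of the run from bottom to top. A trace is \emph{small} if it has at most $2(H+\ell)$ segments.
\end{dfn}

\begin{lem}\label{lem:count}
Small traces have at most $2^{\Oh((H+\ell)(K+\ell)^2)}$ distinct signatures.
\end{lem}

\begin{proof}
The tree formed by the segments takes $\Oh(H+\ell)$ bits to describe. Consider one segment. Its context takes $\Oh(\ell^2)$ bits. By~\eqref{eq:monotone}, the sets $\sh(B,Q)$ of its runs form a strictly increasing chain, so there are at most $K+1$ runs. The chain is described by a list of at most $K$ pairs of cosets, of $\Oh(\ell)$ bits each, and by the set of sizes of its members. The typical sequence of each run takes $\Oh(K)$ bits. In total, a segment takes $\Oh(\ell^2+K\ell+K^2)$ bits.
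\end{proof}

Let $\LL$ be a layout of $G$ of width at most $K$. Its $X$-mixed clusters form a subtree containing the root. Let $\theta(\LL)$ be this subtree, where the cluster $S$ carries the pair $(S\cap X,U_Y[S\cap Y])$.

\begin{lem}\label{lem:trace}
The tree $\theta(\LL)$ is a complete trace that uses only sets $S\cap X$ with $S\in\LL$. It is small if $\mix_\LL(X)\leq H$.
\end{lem}

\begin{proof}
The bounds on $\priv$ and $|\sh|$ follow from Lemma~\ref{lem:split}. The children of a minimal mixed cluster $S$ are $S\cap X$ and $S\cap Y$. If $S$ has exactly one mixed child, then its other child lies within $X$ or within $Y$. These observations give conditions 1 and 2, and condition 3 is immediate.

The lowest node of a segment is a leaf, a node with two children, or a node whose context differs from that of its only child. There are at most $2H-1$ nodes of the first two kinds. For the third kind, consider $\delta(S)=\dim U_X[S\cap X]+\dim U_Y[S\cap Y]$. This quantity is monotone and increases strictly whenever the context changes. It is also superadditive on disjoint sets, because subspaces with disjoint supports form a direct sum. By induction, the subtree at $S$ contains at most $\delta(S)\leq2\ell$ nodes of the third kind.
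\end{proof}

For $R\subseteq V$, we say that a layout $\LL'$ \emph{follows $\LL$ on $R$} if
\begin{itemize}
\item every nonempty set $S'\cap R$ with $S'\in\LL'$ equals $S\cap R$ for some $S\in\LL$, and
\item $\mix_{\LL'}(Z)\leq\mix_\LL(Z)$ for all $Z\subseteq R$.
\end{itemize}
This relation is transitive, and it is preserved when $R$ is replaced by a subset.

\begin{lem}\label{lem:exchange}
Let $\LL$ be a layout of $G$ of width at most $K$, and let $\theta'$ be a complete trace with the same signature as $\theta(\LL)$. Then $G$ has a layout $\LL'$ of width at most $K$ that follows $\LL$ on $Y$, such that $\theta'$ uses every nonempty set $S'\cap X$ with $S'\in\LL'$.
\end{lem}

\begin{proof}
Consider a run of $\theta(\LL)$ with context $(P,Q)$. Write its clusters from bottom to top as $B_i\cup C_i$, $i\in[p]$, with $B_i\subseteq X$ and $C_i\subseteq Y$. Let $B'_1,\dots,B'_q$ be the sets on the corresponding run of $\theta'$. Take the lattice path of Corollary~\ref{cor:path} for the two sequences of values, and create the set $B'_j\cup C_i$ for each of its points $(i,j)$.

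The two runs have the same color, and $\priv(B'_j,Q)\leq\priv(B_i,Q)$. Hence Lemma~\ref{lem:split} gives
\[
\mu(B'_j\cup C_i)\leq\mu(B_i\cup C_i)\leq K.
\]
Consecutive sets on the path are equal, or differ by a buildable set supplied by $\theta'$, or differ by a cluster of $\LL$ inside $Y$. So a layout of width at most $K$ of the first set $B'_1\cup C_1$ extends to one of the last set $B'_q\cup C_p$.

We obtain a layout of the first set by induction over the signature tree.
\begin{itemize}
\item If the run has no child, then $B'_1$ is buildable and $C_1$ is a cluster of $\LL$.
\item If it has two children, then $B'_1\cup C_1$ is the disjoint union of their last sets.
\item Suppose that it has one child. Let $B_0\cup C_0$ and $B'_0$ be the top sets of the child run in $\LL$ and in $\theta'$, and let $Q_0=U_Y[C_0]$. If $Q\neq Q_0$, then $B'_1=B'_0$ and $C_1\setminus C_0$ is a cluster of $\LL$. If $Q=Q_0$, then $B_1\neq B_0$ and $B'_1\neq B'_0$, because the colors differ. In this case $C_1=C_0$ and $B'_1\setminus B'_0$ is buildable. Either way, one attachment leads from $B'_0\cup C_0$ to $B'_1\cup C_1$.
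\end{itemize}
The last set of the topmost run is $V$, so we obtain a layout $\LL'$ of $G$ of width at most $K$. The nonempty intersections of its clusters with $X$ are used by $\theta'$.

Every cluster $S'\in\LL'$ that meets $Y$ has a counterpart $S\in\LL$ with $S\cap Y=S'\cap Y$, such that $S$ meets $X$ if and only if $S'$ does. For $Z\subseteq Y$, the counterpart of a $Z$-mixed cluster is thus $Z$-mixed. Counterparts of disjoint clusters have disjoint nonempty intersections with $Y$. They are therefore not nested, and hence disjoint. This shows that $\LL'$ follows $\LL$ on $Y$.
\end{proof}

\subsection{Compression}

\begin{lem}\label{lem:compress}
Given $G$, $\TT$, $K$, and $H$, an algorithm with running time $2^{\Oh((H+\ell)(K+\ell)^2)}n^{\Oh(1)}$ either returns a layout of $G$ of width at most $K$ or rejects. It does not reject if some layout $\LL$ of width at most $K$ satisfies $\mix_\LL(X)\leq H$ for all $X\in\TT$.
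\end{lem}

\begin{proof}
Assume $n\geq2$, and let $\Sigma$ be the bound of Lemma~\ref{lem:count}. For every $X\in\TT$ other than $V$, we compute a family $\FF_X$ of at most $2n\Sigma+1$ subsets of $X$, including $\emptyset$, with the following property.
\begin{quote}
$(*)$ Let $\LL$ be a layout of $G$ of width at most $K$ with $\mix_\LL(Z)\leq H$ for all $Z\in\TT$ with $Z\subseteq X$. Then some layout $\LL'$ of width at most $K$ follows $\LL$ on $V\setminus X$ and satisfies $S\cap X\in\FF_X$ for all $S\in\LL'$.
\end{quote}

\emph{Leaf node.} For $X=\{v\}$, take $\FF_X=\{\emptyset,X\}$.

\emph{Inner node.} Let $X_1,X_2$ be the children of $X$, and put
\[
\GG_X=\{B_1\cup B_2: B_1\in\FF_{X_1},\ B_2\in\FF_{X_2}\}.
\]
First determine, in order of increasing size, which members of $\GG_X$ have a layout of width at most $K$ with all clusters in $\GG_X$. Then determine all pairs of a root set and a signature that are attained by a small trace using only members of $\GG_X$.

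The second step is a closure computation. Subtrees of small traces are small, and smallness can be read off the signature. Moreover, suppose that we put a new root $(B,Q)$ above zero, one, or two traces. Whether this is allowed, and which signature results, depends only on $(B,Q)$ and on the root sets and signatures of those traces; here we use Lemma~\ref{lem:typical}(2). So we add pairs until no new one appears. With each pair we store the family of sets used by one trace attaining it. This takes time polynomial in $n$, $|\GG_X|$, $\Sigma$, and the number $2^{\Oh(\ell^2)}$ of subspaces $Q$.

Let $\FF_X$ consist of $\emptyset$ and all sets stored with pairs whose root set is $X$. The size bound is immediate.

To prove $(*)$, apply $(*)$ for $X_1$ to $\LL$, obtaining $\LL_1$. This layout follows $\LL$ on $V\setminus X_1\supseteq X_2$, so we may apply $(*)$ for $X_2$ to it, obtaining $\LL_2$. Since $\LL_2$ follows $\LL_1$ on $X_1$, we have $S\cap X\in\GG_X$ for all $S\in\LL_2$. Also, $\LL_2$ follows $\LL$ on $V\setminus X$, and so
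\[
\mix_{\LL_2}(X)=\mix_{\LL_2}(V\setminus X)\leq\mix_\LL(V\setminus X)\leq H.
\]
By Lemma~\ref{lem:trace}, we have stored a complete trace with the signature of $\theta(\LL_2)$. Lemma~\ref{lem:exchange} now supplies $\LL'$.

\emph{Root node.} For $X=V$, we only test whether $V$ has a layout of width at most $K$ with all clusters in $\GG_V$, and return such a layout if there is one. If $\LL$ is as in the statement of the lemma, then the layout $\LL_2$ constructed above passes this test.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algo}]
Add the vertices one at a time, maintaining a layout of width at most $2k$ of the current induced subgraph. Attach each new vertex as a sibling of the old root. This at most doubles the number of external neighborhoods in every old cluster, so it gives a layout $\TT$ of width at most $\ell=4k$.

Apply Lemma~\ref{lem:compress} with $K=2k$ and $H=16k$, which takes time $2^{\Oh(k^3)}n^{\Oh(1)}$. If the algorithm rejects, then by Lemma~\ref{lem:unmix} the current subgraph has module-width greater than $k$, and hence $\cw(G)>k$. If it never rejects, then Lemma~\ref{lem:rao} turns the final layout into a $4k$-expression.
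\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
Kwon~\cite[Lemma~4.1]{Kwon} proves the following. Let $\LL$ have width at most $k$ and let the cut matrix of $X$ have rank at most $r$. Then some layout $\LL'$ of width at most $k$ satisfies $\mix_{\LL'}(X)\leq14r+6+k(10r+4)$, as well as $\mix_{\LL'}(Z)\leq\mix_\LL(Z)$ for every $Z$ that is nested with or disjoint from $X$.

Applying this statement to the clusters of $\TT$ in turn replaces Lemma~\ref{lem:unmix}. We can therefore run the preceding algorithm with $K=k$, $\ell=2k$, and $H=\Oh(k^2)$.
\end{proof}

\section{Lower Bound}

We reduce from the $\Wone$-hard problem \textsc{Multicolored Clique}~\cite{FHRV}. Its input is a graph $\Gamma$ whose $N$ vertices are partitioned into classes $V_1,\dots,V_\kappa$, where $N\geq\kappa\geq2$. The question is whether some clique meets every class. Throughout this section, $c$ is a fixed power of two that determines the gap.

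\subsection{Event Gadget}

\begin{dfn}
Fix an integer $r\geq1$. A \emph{type} is a nonempty subset of $[r]$. An \emph{event system} is a finite nonempty set $\EE$ of \emph{events}, each having at most two clauses and at most two deposits.
\begin{itemize}
\item A \emph{clause} of $e$ is a set of one, two, or three events other than $e$.
\item A \emph{deposit} of $e$ is a set $\Theta$ of types, made \emph{against} some event $f\neq e$.
\end{itemize}
A \emph{schedule} produces $\EE$ from copies of the empty set by two operations. It may unite two disjoint sets produced earlier. It may also add an event $e\notin A$ to a set $A$ produced earlier, provided that every clause of $e$ meets $A$. All sets occurring in a schedule are called its \emph{states}.
\end{dfn}

Two events are \emph{linked} if one lies in a clause of the other. We measure a state $A$ in three ways.
\begin{itemize}
\item $\pool(A)$ counts the pairs of an event $f\notin A$ and a type that some event of $A$ deposits against $f$.
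\item $\opn(A)$ counts the events of $A$ against which some event outside $A$ has a deposit.
\item $\fringe(A)$ counts the events of $A$ that are linked to an event outside $A$.
\end{itemize}
Given an integer $k\geq1$, we set
\[
K=ck,\qquad\sigma=\lceil\log K\rceil+2,\qquad s=\log(8c),\qquad\gamma=s+2^{3s+1}.
\]
Note that $s$ and $\gamma$ are constants.

\begin{lem}\label{lem:events}
Suppose that $r\leq k$ and $256c^2\sigma\leq k$, and that every deposit of $\EE$ has between $2\sigma$ and $k$ types. In time polynomial in $k$ and $|\EE|$, one can construct a graph $G$ with the following properties.
\begin{enumerate}
\item[(a)] If there is a schedule in which every state $A$ satisfies $\pool(A)\leq2k$, $r\cdot\opn(A)\leq k$, and $\gamma\cdot\fringe(A)\leq k$, then $\mw(G)\leq10k$.
\item[(b)] Given a layout of $G$ of width at most $K$, one can assign a cluster $\at(e)$ to every event $e$, and mark at least a quarter of the types in every deposit, such that:
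\begin{enumerate}
\item[(b1)] Every clause of $e$ contains an event $d$ with $\at(d)\subsetneq\at(e)$.
\item[(b2)] For every cluster $S$, there are at most $K$ pairs $(f,x)$ such that $\at(f)\not\subseteq S$ and the type $x$ is marked in a deposit against $f$ of some event $e$ with $\at(e)\subseteq S$.
\end{enumerate}
\end{enumerate}
\end{lem}

\paragraph{Formal Construction.}
We first define a set of \emph{ports}, divided into three layers. Each event owns $2\sigma$ \emph{carrier} ports, $2\sigma$ \emph{relay} ports, and $s+\sigma+r$ \emph{output} ports. Its output ports are divided into $s$ \emph{signal} ports, $\sigma$ \emph{tag} ports, and $r$ \emph{deposit} ports. We identify a type deposited against $f$ with a set of deposit ports of $f$.

Every port $p$ receives a nonempty family $R_p$ of sets of ports. For the ports of an event $e$, these families are as follows.
\begin{itemize}
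\item For an output port, $R_p$ consists of all sets of relay ports of $e$.
\item For a relay port, $R_p$ consists of all sets of carrier ports of $e$.
\item For a carrier port, $R_p$ consists of $\emptyset$ and the sets specified next.
\end{itemize}
Distribute the types of each deposit $\Theta$ of $e$ as evenly as possible over the carrier ports of $e$. Each port receives at least $\lfloor|\Theta|/(2\sigma)\rfloor\geq|\Theta|/(4\sigma)$ of them.

For each clause $D$ of $e$, let $n_D=\lceil2K/(\sigma2^{s|D|})\rceil$. Then
\begin{equation}\label{eq:clause}
\sigma n_D2^{s|D|}>K
\qquad\text{and}\qquad
2\sigma n_D2^{s(|D|-1)}\leq\frac{4K}{2^s}+2\sigma2^{2s}=\frac k2+128c^2\sigma\leq k.
\end{equation}
In particular, $2\sigma n_D\leq k\leq2^\sigma$. So we can choose $2\sigma n_D$ distinct sets of tag ports of $e$ and allot $n_D$ of them to each carrier port $p$ of $e$. Add to $R_p$ every union of a set allotted to $p$ with an arbitrary set of signal ports of events in $D$. We call these unions the \emph{clause sets} of $D$.

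The vertices of $G$ are the pairs $(p,\rho)$ with $\rho\in R_p$. Two vertices $(p,\rho)$ and $(p',\rho')$ are adjacent if $p'\in\rho$ or $p\in\rho'$. Every event contributes $k^{\Oh(1)}$ vertices.

\paragraph{Behavior of the Gadget.}
A port $p$ \emph{watches} the ports that occur in members of $R_p$. Carriers watch only outputs, outputs watch only relays, and relays watch only carriers. A port $p$ is \emph{full} in $S\subseteq V(G)$ if $S$ contains all vertices $(p,\rho)$. The \emph{residue} of $(p,\rho)\in S$ is the set of ports in $\rho$ that are not full in $S$. We use two observations.
\begin{enumerate}
\item[(O1)] The external neighborhood of $(p,\rho)\in S$ is determined by $p$ and the residue. If all ports watching $p$ are full, then it is determined by the residue alone.
\item[(O2)] Two vertices of $S$ in the same layer with different residues have different external neighborhoods.
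\end{enumerate}
The first is immediate from the definition of the edges. For the second, take a port $q$ in exactly one of the two residues and a vertex $(q,\rho')\notin S$. The set $\rho'$ contains no port from the layer of the two vertices, so $(q,\rho')$ is adjacent to exactly one of them.

\begin{proof}[Proof of Lemma~\ref{lem:events}]
(a) For a state $A$, let $V_A$ be the set of vertices of its events. We turn the schedule into a layout. A union of states becomes a union of clusters. To add an event, we attach its vertices one at a time: first those of its carrier ports, then those of its relay ports, and finally those of its output ports.

Consider $V_A$. Relay and output vertices have empty residue, and carrier and relay ports are watched only by full ports. By (O1), the nonempty external neighborhoods arise in three ways. Output ports watched from outside $A$ contribute at most $s\cdot\fringe(A)+r\cdot\opn(A)$. Deposits contribute at most $\pool(A)$. Clauses not contained in $A$ contribute at most $2\cdot2^{3s}\fringe(A)$. Hence $\mu(V_A)\leq4k+1$.

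Now suppose that some vertices of $e$ have been attached to $V_A$. We count their pairs of port and residue. Every clause of $e$ meets $A$, so it contributes at most $k$ pairs by~\eqref{eq:clause}. Every deposit contributes at most $k$ pairs. The empty sets at the carriers contribute at most $2\sigma$. By the order of attachment, all relay and output vertices that are present have empty residue, so they contribute at most $3\sigma+s+r$. The total cost of the cluster is at most
\[
(4k+1)+4k+5\sigma+s+r\leq10k.
\]

(b) Let $p$ be a relay or output port, and let $J$ be the set of the $2\sigma$ ports that it watches. We claim that if $p$ is full in a cluster $S$, then more than $\sigma$ ports of $J$ are full in some child of $S$. Indeed, some child contains at least $2^{2\sigma-1}$ vertices $(p,\rho)$. If at most $\sigma$ ports of $J$ were full there, then these vertices would have at least $2^{\sigma-1}>K$ residues, contradicting (O2).

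Call $e$ \emph{active} in $S$ if some output port of $e$ is full in $S$. In that case, two applications of the claim give a child of $S$ in which a strict majority of the relays of $e$ and a strict majority of the carriers of $e$ are full. In particular, $e$ cannot be active in two disjoint clusters. So there is a unique minimal cluster $\at(e)$ in which $e$ is active, and $e$ is active in $S$ exactly if $\at(e)\subseteq S$.

Choose a child $S_e$ of $\at(e)$ in which more than $\sigma$ carriers of $e$ are full. Mark the types that were distributed to these carriers. This marks at least a quarter of every deposit.

Let $D$ be a clause of $e$. No tag port of $e$ is full in $S_e$. If no event of $D$ were active in $S_e$, then every clause set of $D$ would equal its residue. The full carriers would then supply at least $\sigma n_D2^{s|D|}>K$ residues, contradicting (O2). This proves (b1).

Finally, each pair $(f,x)$ counted in (b2) gives a carrier vertex of $S$ whose residue is the nonempty set $x$ of deposit ports of $f$. Different pairs give different residues, so (b2) follows from (O2).
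\end{proof}

\subsection{A Formula with a Gap}

A \emph{certificate} of a monotone formula is a subtree that contains the root, all children of each of its $\wedge$-gates, and exactly one child of each of its $\vee$-gates. The next lemma uses the hashing idea behind the inapproximability results of Marx~\cite{Marx}. Related code-based constructions appear in Karthik, Laekhanukit, and Manurangsi~\cite{KLM}. Put $a=\binom\kappa2$.

\begin{lem}\label{lem:formula}
Let $g\geq1$ and $t=2\kappa g^2a$. In time $f(\kappa,g)N^{\Oh(1)}$, for a computable $f$, one can either conclude that $\Gamma$ has no multicolored clique or construct a monotone formula $\Phi$ of depth four with the following properties. Its leaves are labeled with edges of $\Gamma$, and:
\begin{enumerate}
\item If $\Gamma$ has a multicolored clique, then some certificate has $t$ leaves and $a$ distinct labels.
\item Otherwise, every certificate has more than $g$ distinct labels.
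\end{enumerate}
\end{lem}

\begin{proof}
Let $L=2\kappa g^2$, and choose a prime $q$ with $\max(L,N^{1/\kappa})\leq q\leq4LN^{1/\kappa}$. Assign distinct polynomials $\pi_v\in\mathbb F_q[x]$ of degree less than $\kappa$ to the vertices $v$. Fix a set $I\subseteq\mathbb F_q$ of size $L$, and define
\[
\Phi=\bigwedge_{x\in I}\ \bigvee_{y\in\mathbb F_q^\kappa}\ \bigwedge_{1\leq i<j\leq\kappa}\ \bigvee_{\substack{uv\in E(\Gamma),\ u\in V_i,\ v\in V_j\\ \pi_u(x)=y_i,\ \pi_v(x)=y_j}} uv.
\]
For each $x$, omit those $y$ for which an innermost disjunction is empty. Since $q^\kappa\leq(4L)^\kappa N$, the formula can be built in the stated time.

Given a clique $v_1,\dots,v_\kappa$, choose $y=(\pi_{v_1}(x),\dots,\pi_{v_\kappa}(x))$ for every $x$, and then choose the edges $v_iv_j$. This proves the first property. It also shows that we may reject if all $y$ were omitted for some $x$.

Conversely, suppose that a certificate has at most $g$ labels. These edges have at most $2g$ endpoints. As $(\kappa-1)\binom{2g}2<L$, there is an $x\in I$ at which the polynomials of these endpoints take distinct values. Consider the vector $y$ and the $a$ edges that the certificate chooses for this $x$. All their endpoints in $V_i$ have the value $y_i$, so they coincide. Hence these edges form a multicolored clique.
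\end{proof}

\subsection{Complete Construction}

\paragraph{Setup.}
Let $h=4c$ and $g=4ac+4$, and obtain $\Phi$ and $t$ from Lemma~\ref{lem:formula}. Let $\Delta$ be the least multiple of $a$ with
\[
\Delta\geq\max\{a(g+1)^2,\ 8(h+1),\ \gamma(2t+6h+5)\}.
\]
For an integer $m$, put
\[
k=\Delta m,\qquad w=k/a,\qquad r=2m+2.
\]
Choose the least $m\geq1$ such that $m^3\geq2\log N$, $2^m\geq mk$, and $m\geq256c^2\sigma$. The last two conditions hold as soon as $m$ exceeds a computable function of $\kappa$. Therefore
\begin{equation}\label{eq:parameter}
k^3\leq F(\kappa)\log N
\end{equation}
for a computable function $F$.

\paragraph{Encoding the Edges.}
Take a prime field $\mathbb F$ with $2^m<|\mathbb F|<2^{m+1}$, and identify the pairs in $\mathbb F^2$ with distinct types. Since $|\mathbb F|^{m^2}\geq N^2$, we can assign distinct polynomials $\varphi_\varepsilon$ of degree less than $m^2$ to the edges $\varepsilon$ of $\Gamma$. Fix disjoint sets $J_1,\dots,J_m\subseteq\mathbb F$ of size $w$, and let
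\[
\Theta_{\varepsilon,j}=\{(x,\varphi_\varepsilon(x)):x\in J_j\}.
\]

\begin{lem}\label{lem:code}
For any $g+1$ distinct edges $\varepsilon_0,\dots,\varepsilon_g$, there is a $j\in[m]$ with the following property. If $\Theta'_i\subseteq\Theta_{\varepsilon_i,j}$ and $|\Theta'_i|\geq w/4$ for all $i$, then $|\Theta'_0\cup\dots\cup\Theta'_g|>K$.
\end{lem}

\begin{proof}
Two of the polynomials agree in fewer than $m^2$ points. By averaging over $j$, there is a $j$ for which the sizes of all pairwise intersections of the sets $\Theta_{\varepsilon_i,j}$ sum to at most $(g+1)^2m\leq w$. The union then has size at least $(g+1)w/4-w=(ac+\frac14)w>ck$.
\end{proof}

\paragraph{Blocks.}
Replace every leaf $\varepsilon$ of $\Phi$ by a conjunction of $m$ leaves with labels $(\varepsilon,1),\dots,(\varepsilon,m)$. Then make the formula binary: suppress gates with one child, and bracket all other gates from the right, as in $x_1\vee(x_2\vee(\cdots))$. Call the result $\Psi$. Every root-to-leaf path of $\Psi$ steps to a left child at most five times.

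A \emph{block of height $0$} is a single node. A \emph{block of height $i\geq1$} is a copy of $\Psi$ in which every leaf is replaced by a block of height $i-1$. These smaller blocks are its \emph{subblocks}, and they inherit the labels of the leaves they replace. Let $T$ be a block of height $h$, viewed as a binary tree. We write $z_\beta$ for the root of a block $\beta$ occurring in $T$.

\paragraph{Events.}
Every node of $T$ is an event. In addition, every block $\beta$ has a \emph{switch} event $e_\beta$, and every block of positive height has \emph{anchor} events $u_{\beta,1},\dots,u_{\beta,m}$.

The clauses are as follows. Here $z^+$ is the parent of $z$ in $T$, and it is omitted if $z$ is the root of $T$.
\begin{itemize}
\item An $\vee$-gate $z$ with children $z_1,z_2$ has the clause $\{z^+,z_1,z_2\}$.
\item An $\wedge$-gate $z$ with children $z_1,z_2$ has the clauses $\{z^+,z_1\}$ and $\{z^+,z_2\}$.
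\item The only node $z$ of a block $\beta$ of height $0$ has the clause $\{z^+,e_\beta\}$.
\item If $\beta'$ is a subblock of $\beta$ with label $(\varepsilon,j)$, then $e_{\beta'}$ has the clause $\{u_{\beta,j}\}$.
\end{itemize}
Only switches have deposits.
\begin{itemize}
\item Every switch $e_\beta$ deposits a fixed set of $k$ types against $z_\beta$. We call this the \emph{load} of $\beta$.
\item If $\beta'$ is a subblock of $\beta$ with label $(\varepsilon,j)$, then $e_{\beta'}$ deposits $\Theta_{\varepsilon,j}$ against $e_\beta$.
\end{itemize}
We have $r\leq k$ and $k\geq w\geq m\geq256c^2\sigma$, so Lemma~\ref{lem:events} applies. Let $G$ be the resulting graph. As $h$ is constant, $G$ can be constructed in time $f(\kappa)N^{\Oh(1)}$ for a computable $f$.

\begin{lem}\label{lem:yes}
If $\Gamma$ has a multicolored clique, then $\mw(G)\leq10k$.
\end{lem}

\begin{proof}
The clique gives a certificate of $\Psi$ that has, for each $j\in[m]$, exactly $t$ leaves with a label $(\varepsilon,j)$. Only $a$ different edges $\varepsilon$ occur in these labels. In every block, we call the gates and subblocks in this certificate \emph{chosen}. A block is \emph{finished} in a state if all its events are present, including those of the blocks inside it. We describe a schedule by two recursive procedures.

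The procedure $\textsc{Release}(z)$ adds $z$. If $z=z_\beta$ for a block $\beta$, it next adds $e_\beta$ and the anchors of $\beta$. Then it calls itself on the left child and on the right child of $z$, if they exist.

The procedure $\textsc{Prove}(\beta)$ first adds $e_\beta$. If $\beta$ has height $0$, it then adds $z_\beta$ and stops. Otherwise, it performs two steps.
\begin{enumerate}
\item For $j=1,\dots,m$ in turn, start a new \emph{branch} from the empty state. Add $u_{\beta,j}$ to it. On this branch, call $\textsc{Prove}$ for the $t$ chosen subblocks with a label $(\varepsilon,j)$, one after another. Then unite the branch with the state containing $e_\beta$.
\item Add the chosen gates of this copy of $\Psi$ bottom-up. Directly after adding an $\vee$-gate, call $\textsc{Release}$ on its child that is not chosen.
\end{enumerate}
Calling $\textsc{Prove}(T)$ on the empty state produces all events.

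Every addition is allowed. Whenever $\textsc{Release}(z)$ is called, the gate $z^+$ is present, and it satisfies all clauses of $z$. The switch and all anchors of the block whose copy of $\Psi$ contains the gate $z^+$ are present as well, so a switch added by $\textsc{Release}$ has its anchor. A switch added by $\textsc{Prove}$ is either $e_T$ or has its anchor on the current branch. The root of a block of height $0$ is added by $\textsc{Prove}$ after its switch, and chosen gates are added after their chosen children.

Consider a nonempty state $A$ on the branch started by $u_{\beta,j}$. It consists of this anchor, some finished subblocks of $\beta$, and the events that at most one ongoing call $\textsc{Prove}(\beta')$ has added to this branch or united with it. States of the outermost call consist only of the last part. Inside the ongoing call, at most one recursion of $\textsc{Release}$ is in progress. Call a block \emph{pending} if it is unfinished and its root or switch lies in $A$. Only $\beta'$ and blocks on the current path of that recursion can be pending, so there are at most $h+1$ pending blocks.

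\emph{Pool.} The deposits against $e_\beta$ are sets $\Theta_{\varepsilon,j}$ for at most $a$ edges $\varepsilon$, so they contribute at most $aw=k$. The load of $\beta'$ contributes at most $k$. Every other deposit of an event in $A$ is against an event in $A$. This is because $e_{\beta'}$ is present before any branch is united with it, and because $\textsc{Release}$ adds a switch only after both targets of its deposits. Thus $\pool(A)\leq2k$.

\emph{Open events.} Only roots and switches of pending blocks are counted by $\opn(A)$. Thus $r\cdot\opn(A)\leq4m\cdot2(h+1)\leq k$.

\emph{Fringe.} Every switch in $A$ has its anchor in $A$. The only anchors that can be in the fringe are $u_{\beta,j}$ and those of pending blocks, at most $1+(h+1)m$ in total. At most one link between a leaf of $T$ and its switch leaves $A$.

All remaining links are edges of $T$. Consider those leading from a node in $A$ to a parent outside $A$. At most $t$ of them start at roots of subblocks of $\beta$. The others start at pairwise incomparable nodes of the certificate in $\beta'$, so there are at most $tm$ of them. An edge from a node in $A$ to a child outside $A$ starts at the node added last, or at a node where the current recursion of $\textsc{Release}$ stepped to the left. There are at most $5h+2$ such edges. Altogether,
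\[
\fringe(A)\leq(h+1)m+tm+t+5h+4\leq(2t+6h+5)m\leq k/\gamma.
\]
Lemma~\ref{lem:events}(a) now gives $\mw(G)\leq10k$.
\end{proof}

\begin{lem}\label{lem:no}
If $\Gamma$ has no multicolored clique, then $\mw(G)>ck$.
\end{lem}

\begin{proof}
Suppose that $G$ has a layout of width at most $K=ck$, and apply Lemma~\ref{lem:events}(b). Call a node $z$ of $T$ \emph{earned} if it is the root of $T$ or $\at(z)\subsetneq\at(z^+)$. For an earned node, (b1) cannot be witnessed by the parent. Hence an earned $\vee$-gate has an earned child, and both children of an earned $\wedge$-gate are earned.

We claim that every block $\beta$ of positive height with an earned root has a subblock $\beta'$ with an earned root such that
\begin{equation}\label{eq:nest}
\at(e_\beta)\subseteq\at(e_{\beta'})\qquad\text{and}\qquad\at(z_{\beta'})\subsetneq\at(z_\beta).
\end{equation}
Following earned children from $z_\beta$ gives a certificate of $\Psi$. Every subblock $\beta'$ at a leaf of this certificate has an earned root and satisfies the second relation in~\eqref{eq:nest}. By Lemma~\ref{lem:formula}, the corresponding certificate of $\Phi$ has $g+1$ distinct labels $\varepsilon_0,\dots,\varepsilon_g$. Choose $j$ by Lemma~\ref{lem:code}. The certificate of $\Psi$ contains subblocks with labels $(\varepsilon_0,j),\dots,(\varepsilon_g,j)$.

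By (b1), the clusters assigned to the switches of these $g+1$ subblocks all contain $\at(u_{\beta,j})$. They therefore form a chain. Let $S=\at(e_{\beta'})$ be the largest of them. By Lemma~\ref{lem:code}, more than $K$ types are marked in the deposits of these switches against $e_\beta$. So (b2) forces $\at(e_\beta)\subseteq S$, which proves the claim.

Starting from $\beta_h=T$ and applying the claim $h$ times, we obtain blocks $\beta_h,\dots,\beta_0$ with earned roots. The clause of $z_{\beta_0}$ must be witnessed by $e_{\beta_0}$. Together with~\eqref{eq:nest}, this gives
\[
\at(e_{\beta_h})\subseteq\dots\subseteq\at(e_{\beta_0})\subsetneq\at(z_{\beta_0})\subsetneq\dots\subsetneq\at(z_{\beta_h}).
\]
At the cluster $S=\at(e_{\beta_0})$, the loads of all $h+1$ blocks are counted in (b2). They are made against distinct events, so they contribute at least $(h+1)k/4>K$ pairs. This is a contradiction.
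\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Suppose that such an algorithm exists for some $\alpha$, and fix a power of two $c\geq20\alpha$. Given an instance of \textsc{Multicolored Clique} that is not already rejected by Lemma~\ref{lem:formula}, construct $G$ and put $k'=20k$. By Lemmas~\ref{lem:rao}, \ref{lem:yes}, and~\ref{lem:no}, we have $\cw(G)\leq k'$ if there is a multicolored clique, and $\cw(G)>ck\geq\alpha k'$ otherwise. So running the algorithm on $(G,k')$ decides the instance.

The total running time is $2^{\lambda(k)}f(\kappa)N^{\Oh(1)}$, where $\lambda(k)=o(k^3)$ and $f$ is computable. There is a threshold $k_0(\kappa)$ beyond which $\lambda(k)\leq k^3/F(\kappa)$. For $k\geq k_0(\kappa)$, inequality~\eqref{eq:parameter} gives $2^{\lambda(k)}\leq N$. For smaller $k$, the factor $2^{\lambda(k)}$ is bounded by a function of $\kappa$. Hence \textsc{Multicolored Clique} is fixed-parameter tractable, and $\FPT=\Wone$.
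\end{proof}

\section{Conclusion and Open Problems}

Assuming $\FPT\neq\Wone$, the optimal parameter dependence for approximating clique-width is $2^{\Theta(k^3)}$ for every constant ratio of at least four. For ratio two, and for computing module-width exactly, our bounds leave a gap between the exponents $k^3$ and $k^4$. The difference comes from the number of mixed clusters that remain when the width may not increase.

Our lower bound concerns constant ratios, because the size of the constructed graph is exponential in the ratio. It remains open whether an expression with $k^{\Oh(1)}$ labels can be found in single-exponential time, or even in polynomial time.

Finally, the reduction relies on many separate branches of the layout. It would be interesting to know whether the optimal exponent is smaller for linear clique-width.

\end{document}
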